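# Local pseudodeformation rings and the categorical p-adic Langlands correspondence for GL₂(ℚ_p) at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pseudodeformation rings of the Galois group of any p-adic field, in any dimension, are flat, reduced and Gorenstein. They are the derived global functions on the stack of Galois representations. We then compute every block of p-adic representations of GL₂(ℚ_p) by one formula and prove the two isomorphisms conjectured by Paškūnas and Tung. Finally, for every prime including 2, we identify the bounded derived category of a block with an explicit category of coherent complexes on the Galois stack.

## 1. Results

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$. The prime $p$ is arbitrary throughout.

### 1.1. All dimensions and all p-adic fields

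Let $F/\mathbb Q_p$ have degree $n$ and absolute Galois group $\Gamma$. Let $\bar\rho:\Gamma\to\mathrm{GL}_d(k)$ be a direct sum of absolutely irreducible representations. We consider three rings.

- $R$ is the universal deformation ring of the determinant law of $\bar\rho$ [Ch].
- $E$ is the Cayley–Hamilton quotient of $R[[\Gamma]]$. It is finite over $R$ [WE].
- $A$ is the finite type $R$-algebra classifying homomorphisms $E\to M_d(-)$ compatible with determinants. It is called $A^{\rm gen}$ in [PT, BIP]. The group $G=\mathrm{GL}_d$ acts on it.

A superscript $\psi$ means that the determinant is fixed to be $\psi:\Gamma\to\mathcal O^\times$.

**Theorem A.**

1. The natural maps $R\to A^G$ and $E\to M_d(A)^G$ are isomorphisms, and $H^i(G,A)=H^i(G,M_d(A))=0$ for $i>0$.
2. $R$ and $E$ are $\mathcal O$-flat, and $R$ is reduced and Gorenstein.
3. The same holds for $R^\psi,E^\psi,A^\psi$. Moreover, $R^\psi$ and $R^\psi/\varpi$ are normal domains.

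*Previous results.* Wang-Erickson [WE] showed that $R\to A^G$ is an adequate homeomorphism, and an isomorphism if $\bar\rho$ is multiplicity free. Böckle–Iyengar–Paškūnas [BIP, Corollaries 5.10, 5.11] showed that $R^\psi[1/p]$ is normal and that the reduced quotient of $R^\psi$ is a flat domain. They obtain flatness of $R^\psi$ itself for multiplicity-free $\bar\rho$.

### 1.2. The group GL₂(ℚ_p)

Let $\mathfrak B$ be a block of locally finite smooth $\mathcal O$-torsion representations of $\mathrm{GL}_2(\mathbb Q_p)$ with central character $\zeta$. Assume its irreducible objects are absolutely irreducible. It corresponds to a two-dimensional $\bar\rho$ with $F=\mathbb Q_p$. Fix $\psi=\zeta\varepsilon$, where $\varepsilon$ is the cyclotomic character, and omit the superscript $\psi$.

Let $J\subset E$ be the ideal generated by commutators, let $K=\operatorname{Frac}R$, and put
$$J^{-1}=\{x\in E\otimes_RK: xJ\subset E\},\qquad \mathbb E=\begin{pmatrix}E&J^{-1}\\ J&E\end{pmatrix}.$$

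**Theorem B.** $\mathbb E$ is a finite $R$-algebra, and $\mathfrak B$ is equivalent to the category of discrete right $\mathbb E$-modules. The Paškūnas–Tung map from $R$ to the centre of $\mathfrak B$ is an isomorphism.

Let $\mathfrak X=[\operatorname{Spec}A/\mathrm{SL}_2]$, with universal representation $\mathcal V$. Let $q:\mathfrak X_B\to\mathfrak X$ classify $\Gamma$-stable lines in $\mathcal V$, with quotient line bundle $\mathcal O(1)$. The *Eisenstein complexes* are $\mathcal E_j=Rq_*\mathcal O(j)$.

Call a complex *odd* if the centre $\mu_2$ acts through its nontrivial character. The index $j$ will always be odd. Put
$$\mathcal W=\{\mathcal N\in D^b_{\rm coh}(\mathfrak X)\text{ odd}:\ \operatorname{RHom}(\mathcal E_j,\mathcal N)=0\text{ for all }j<0\}.$$

**Theorem C.** The sheaf $\mathcal T=\mathcal V\oplus J\mathcal V$ satisfies $\operatorname{REnd}(\mathcal T)=\mathbb E$, and
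$$\operatorname{RHom}(\mathcal T,-):\mathcal W\longrightarrow D^b(\text{finite right }\mathbb E\text{-modules})$$
is an equivalence. Hence there is an $R$-linear fully faithful functor
$$\mathfrak A:D^b(\text{finite length objects of }\mathfrak B)\longrightarrow D^b_{\rm coh}(\mathfrak X).$$
Its essential image consists of the objects of $\mathcal W$ whose cohomology is killed by a power of $\mathfrak m_R$. It recovers Colmez's functor $\check{\mathbf V}$ by the formula $\operatorname{RHom}(\mathcal V,\mathfrak A(\pi))=\check{\mathbf V}(\pi^\vee)^\vee$.

*Previous results.*

- Paškūnas [Pa1, Pa2] computed the blocks, except when $p\le3$ and $\bar\rho=\chi\oplus\chi\bar\varepsilon$.
- Paškūnas–Tung [PT] proved finiteness for all blocks. In their §1.2 they pose the problem of computing the remaining blocks. They also conjecture that $E$ is torsion free and that $R$ is the centre.
- For $p\ge5$, Johansson–Newton–Wang-Erickson [JNW] embedded the derived category of a block into $\operatorname{IndCoh}(\mathfrak X)$.
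- Also for $p\ge 5$, Dotto–Emerton–Gee [DEG] treated all smooth representations, using the Emerton–Gee stack. A computation of their essential image is sketched in [EGH, §7.5], and [DEG] defers the details.
- Dowd [Dow] extended the embedding of [JNW] to $p=3$, without computing the block. His main theorem does not assert that irreducible representations go to bounded coherent complexes.

Theorems A and B settle the local questions of [PT, §1.2]. Theorem C adds the prime $2$, boundedness and coherence at $p=3$, and the essential image for every $p$. It concerns finite length representations. We do not extend the non-admissible part of [DEG] to $p\le 3$.

*Sources of the methods.* Section 3.1 is inspired by the case $\ell\ne p$ in [FS, Chapter VIII] and by the use of good filtrations in [JNW]. The weight arguments follow Teleman [Te] and Halpern-Leistner [HL]. The global dimension argument follows Špenko–Van den Bergh [SV]. Studying a weight window by pushing forward to a smooth stack is an idea used by Halpern-Leistner and by Pădurariu–Toda.

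## 2. A presentation by one matrix equation

We work in the setting of §1.1. We assume $d\ge2$, since $d=1$ is class field theory.

### 2.1. Cited results

**(I) Invariants of matrices** [Don, Zu, Va, DP]. Let $C_r=\mathcal O[M_d^r]$.

- (a) $H^i(G,C_r)=0$ for $i>0$.
- (b) $C_r^G$ is generated by the coefficients of the characteristic polynomials of words in the generic matrices. The generic matrices generate $M_d(C_r)^G$ as an algebra over $C_r^G$.
- (c) The generic matrices define the universal $d$-dimensional determinant on the free algebra, with values in $C_r^G$. Its Cayley–Hamilton algebra is $M_d(C_r)^G$.

For completeness, we deduce the last assertion from the others. Let $(\mathcal C,D)$ be that Cayley–Hamilton algebra. Its adjugate is anti-multiplicative, as one sees by replacing $a$ with $a+t$ and inverting $D(a+t)$. Adjoin a free variable $y$. For $z=z_0+\sum u_iyv_i+(\text{higher terms in }y)$, put
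$$D'(z)=D(z_0)+\sum v_i\operatorname{adj}(z_0)u_i$$
in the square-zero extension $C_r^G\oplus\mathcal C$. This is a determinant, and the trace of $ey$ is $e$. If $e\in\mathcal C$ vanishes on the generic matrices, then $\operatorname{tr}(ey)=0$ in $C_{r+1}^G$, so $e=0$ by universality.

**(II) Framed deformations** [BIP, Theorems 1.1, 1.2, 1.5, Corollary 1.3]. The completion of $A$ at $\bar\rho$ is the framed deformation ring $R^\square$. It is reduced of dimension $1+(n+1)d^2$. It is flat over the deformation ring of $\det\bar\rho$,
$$R_{\det}\cong\mathcal O[\mu_{p^\infty}(F)][[y_0,\dots,y_n]].$$
The rings $R^{\square,\psi}$ and $R^{\square,\psi}/\varpi$ are normal domains. We also use $\dim R/\varpi=1+nd^2$ [BJ].

### 2.2. The presentation

Put $m=n+2$. Choose a surjection onto $\Gamma$ from the free profinite group $\mathcal F$ on $x_1,\dots,x_m$ [NSW, Theorem 7.4.1]. Let $N$ be its kernel.

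Let $W$ be a simple $\mathbb F_p[[\Gamma]]$-module. Inflation–restriction and the Euler characteristic formula give
$$\dim\operatorname{Hom}_\Gamma(N,W)=(m-1)\dim W+h^0(W)-h^1(W)+h^2(W)=\dim W.$$
So the maximal abelian pro-$p$ quotient of $N$ has the same cosocle as $\mathbb Z_p[[\Gamma]]$. It is therefore generated, as a module, by one element $w\in N$.

Let $R_0=\mathcal O[G^m]^G$ and let $\tilde R$ be its completion at $\bar\rho$. Put
$$\tilde A=\mathcal O[G^m]\otimes_{R_0}\tilde R,\qquad \tilde E=M_d(\tilde A)^G.$$
By (I) and flat base change, $\tilde A^G=\tilde R$, and $\tilde E$ is the Cayley–Hamilton algebra over $\tilde R$ of the discrete free group. It is finite over $\tilde R$, and its simple modules are the summands of $\bar\rho$. In particular, the generic representation extends continuously to $\tilde\rho:\mathcal F\to\tilde E^\times$.

There are surjections $\tilde R\to R$ and $\tilde E\to E$, compatible with characteristic polynomials.

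**Lemma 2.1.** Every nonempty closed $G$-stable subset of $\operatorname{Spec}\tilde A$ contains $\bar\rho$.

*Proof.* Its image in $\operatorname{Spec}\tilde R$ is closed [Se], so it meets the closed fibre. Every orbit in that fibre has its semisimplification $\bar\rho$ in its closure. ∎

**Proposition 2.2.** Let $f=\tilde\rho(w)-1$, and let $I\subset\tilde A$ be generated by its entries. Then $A=\tilde A/I$, and the Koszul complex $\tilde A\otimes\bigwedge^\bullet M_d$ of $f$ is an equivariant resolution of $A$.

*Proof.* The group $N$ acts trivially on the simple $\tilde E$-modules, so its image in $(\tilde E/\tilde Ef\tilde E)^\times$ is pro-$p$. By the choice of $w$, this image has trivial abelianization. It is therefore trivial. Thus a compatible representation of $\tilde E$ factors through $(R,E)$ exactly when it kills $f$. This proves $A=\tilde A/I$.

The completion of $\tilde A$ at $\bar\rho$ is regular of dimension $1+md^2$. By (II), the $d^2$ entries of $f$ form a regular sequence there. The higher Koszul homology modules are finite and equivariant, so they vanish by Lemma 2.1. ∎

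## 3. Proof of Theorem A

### 3.1. Invariants

We identify $M_d$ with its dual by the trace.

**Lemma 3.1.** Let $Q$ be a direct sum of tensor products of symmetric powers of $M_d$. Then
$$H^s(G,\tilde A\otimes Q\otimes\textstyle\bigwedge^iM_d)=0\quad\text{for }s\ge\max(i,1).$$

*Proof.* For $i=0$, use (I)(a) and flat base change. For $i\ge1$, use induction and the exact Koszul sequence
$$0\to\textstyle\bigwedge^i\to\bigwedge^{i-1}\otimes\operatorname{Sym}^1\to\dots\to\operatorname{Sym}^i\to0.$$
The term containing $\bigwedge^{i-1-l}$ contributes through its cohomology in degree $s-l\ge i-l$, which vanishes. ∎

Let $W$ be $\mathcal O$ or $M_d$. The ideal $I$ has a resolution with $\tilde A\otimes\bigwedge^iM_d$ in cohomological degree $1-i$, for $i\ge1$. Lemma 3.1 gives $H^{>0}(G,I\otimes W)=0$. Hence
$$H^{>0}(G,A\otimes W)=0,\qquad (A\otimes W)^G=(\tilde A\otimes W)^G/(I\otimes W)^G.$$
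It remains to show that $(I\otimes W)^G$ maps to zero in $R$, respectively $E$.

Let $Y$ be another generic matrix, and let $\mathfrak y\subset\tilde A[Y]$ be the ideal of its entries. Define $\phi:\tilde A[Y]\to\tilde A$ by $Y\mapsto f$. It maps the Koszul resolution of $\mathfrak y$ onto that of $I$. So $\ker(\mathfrak y\to I)$ has a resolution with $\ker\phi\otimes\bigwedge^iM_d$ in degree $1-i$.

Translation by $f$ gives an equivariant isomorphism $\ker\phi\cong\tilde A\otimes\operatorname{Sym}^{>0}M_d$. Lemma 3.1 therefore shows that
$$\phi:(\mathfrak y\otimes W)^G\to(I\otimes W)^G$$
is surjective.

Evaluation at $Y=f$ and evaluation at $Y=0$ give two maps from $(\tilde A[Y]\otimes W)^G$ to $R$, respectively $E$. They agree on the generators in (I)(b), because $f$ maps to zero in $E$. The second map kills $(\mathfrak y\otimes W)^G$, so the first does too. This proves part 1.

### 3.2. The Gorenstein property

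**Lemma 3.2.** Let $P=L_PU_P$ be the parabolic attached to a cocharacter $\nu$, with the sign chosen so that the augmentation ideal $\mathfrak a$ of $\mathcal O[U_P]$ has positive weights. If a $P$-module $M$ has only nonnegative $\nu$-weights, then $R\Gamma(P,M)=R\Gamma(L_P,M_0)$, where $M_0$ is the weight zero part.

*Proof.* The normalized cochains $M\otimes\mathfrak a^{\otimes\bullet}$ compute $R\Gamma(U_P,M)$. Since $\nu$ is central in $L_P$, only weight zero contributes to $L_P$-cohomology. ∎

Let $V$ be the standard representation and put $Z=\operatorname{Spec}A\times(V\setminus0)$. Let $\mathcal H\subset[Z/G]$ be the open substack where the vector $v$ generates the representation. This is a version of Nori's Hilbert scheme.

It classifies locally free quotient modules of $E$ of rank $d$ with the given determinant. So it is a closed subscheme of a Grassmannian of the finite $R$-module $E$, and $h:\mathcal H\to\operatorname{Spec}R$ is projective.

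**Lemma 3.3.** For $W=\mathcal O$, $M_d$ or $\det^{-1}$, restriction gives $R\Gamma([Z/G],W)\cong R\Gamma(\mathcal H,W)$.

*Proof.* By Proposition 2.2 and flat base change, we may replace $Z$ by $G^m\times(V\setminus0)$ and $W$ by $W'=W\otimes\bigwedge^iM_d$. Stratify the non-cyclic locus by the rank $r$ of the subrepresentation generated by $v$, where $1\le r<d$. We show that the equivariant local cohomology along each stratum vanishes.

Let $P$ be the stabilizer of $\mathcal O^r$, and put $\nu(t)=\operatorname{diag}(1_r,t1_{d-r})$. The stratum is $G\times^PY_r$, where $Y_r\subset P^m\times\mathbb A^r$ is the open set on which $v$ generates $\mathcal O^r$. It is smooth. Its map to the complement of the smaller strata is a proper monomorphism, hence a closed immersion. Its normal bundle $\mathcal N$ has rank
$$c=(m-1)r(d-r)+(d-r).$$
The local cohomology sheaf has an increasing filtration with graded pieces
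$$W'\otimes\det\mathcal N\otimes(\operatorname{Sym}^l\mathcal N^*)^*,\qquad l\ge0.$$

The scheme $Y_r$ is the product of its $\nu$-fixed locus and an affine space whose coordinates have weight $1$. On $Y_r$, the bundle $\mathcal N$ is a quotient of the normal bundle of $Y_r$. It is therefore generated by sections of weight $1$. The weights of $W'$ are at least $-(d-r)-r(d-r)$.

Thus the cohomology on $Y_r$ of each graded piece has weights at least
$$c-(d-r)-r(d-r)=nr(d-r)>0.$$
Its $P$-cohomology vanishes by Lemma 3.2. ∎

Compute the cohomology of $V\setminus0$ and take invariants under the centre of $G$. Together with part 1, this gives
$$R\Gamma(\mathcal H,\mathcal O)=R,\qquad R\Gamma(\mathcal H,M_d)=E,\qquad R\Gamma(\mathcal H,{\det}^{-1})=R[1-d].\tag{1}$$

The same construction for $G^m$ gives a scheme $\mathcal H_0$, projective over $R_0$ and smooth over $\mathcal O$. Its canonical bundle is $\det^{-1}$, because the canonical bundle of $G^m$ and the determinant of $\operatorname{Lie}G$ are equivariantly trivial.

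The scheme $\mathcal H$ is the zero locus in $\mathcal H_0\otimes_{R_0}\tilde R$ of the regular section $f$ of the bundle $M_d$, which has trivial determinant. If $\omega_R^\bullet$ is a dualizing complex of $R$, it follows that $h^!\omega_R^\bullet\cong\det^{-1}[s]$ for some $s$. Grothendieck duality and (1) give
$$\omega_R^\bullet=\operatorname{RHom}_R(Rh_*\mathcal O,\omega_R^\bullet)=Rh_*h^!\omega_R^\bullet=R[s+1-d].$$
Hence $R$ is Gorenstein.

### 3.3. Flatness and fixed determinant

The ring $A$ is reduced and flat over $R_{\det}$. To see this, apply (II) and Lemma 2.1 to the nilradical and to the modules $\operatorname{Tor}_1^{R_{\det}}(R_{\det}/\mathfrak b,A)$, for ideals $\mathfrak b$. Part 2 follows.

Consequently $\mathcal H$ is flat over $R_{\det}$. By (1), Čech complexes give finite right resolutions of $R$ and $E$ by flat $R_{\det}$-modules. So $R$ and $E$ are flat over $R_{\det}$. It follows that $R^\psi$ and $E^\psi$ are $\mathcal O$-flat. The fibre $R\otimes_{R_{\det}}k$ is Gorenstein, so $R^\psi$ is Gorenstein. Its dimension is $1+n(d^2-1)$.

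Since $R_{\det}$ is Gorenstein, every flat $R_{\det}$-module $M$ satisfies
$$\operatorname{RHom}_{R_{\det}}(\mathcal O,M)\cong (M\otimes_{R_{\det},\psi}\mathcal O)[-n-1].$$
The functor on the left commutes with $R\Gamma(G,-)$ on complexes bounded below. Applying it to part 1 proves part 1 with fixed determinant.

Finally, the non-normal loci of $A^\psi$ and $A^\psi/\varpi$ are closed and $G$-stable, as are their connected components. By (II) and Lemma 2.1, both rings are normal domains. So are their rings of invariants. These are $R^\psi$ and $R^\psi/\varpi$, since $H^1(G,A^\psi)=0$. Theorem A is proved. ∎

## 4. Eisenstein complexes

From now on we use the setting and notation of §1.2. In particular, $R$ is a domain of dimension $4$, and $E$ and $\mathcal V$ are torsion free over $R$. The cohomology of $\mathrm{GL}_2$ and of $\mathrm{SL}_2$ agree on $\mathrm{PGL}_2$-modules, so Theorem A gives $\operatorname{REnd}(\mathcal V)=E$.

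Suppose first that $\bar\rho$ is irreducible. Then $J=E=M_2(R)$, the stack $\mathfrak X$ is $B\mu_2$ over $R$, and all $\mathcal E_j$ vanish. Theorems B and C follow from [PT, Proposition 4.18, Theorem 6.13]. So assume $\bar\rho=\chi_1\oplus\chi_2$.

Let $\Lambda$ be the product of the universal deformation rings of the *distinct* characters among $\chi_1,\chi_2$. Let $\delta:\Gamma\to\Lambda^\times$ be the universal character. The ring $\Lambda$ is reduced, $\mathcal O$-flat and equidimensional of dimension $3$.

The algebra $E$ is a quotient of $\mathcal O[[\Gamma]]$ [PT, Proposition 3.1], so $E/J$ is a quotient of $\Lambda$. The representation $\psi\delta^{-1}\oplus\delta$ gives an inverse map. Thus $E/J=\Lambda$, and this is a torsion $R$-module.

### 4.1. A smooth ambient stack

Put
$$S=\tilde A/(\det x_i-\psi(x_i))_{i=1,2,3},\qquad \mathfrak S=[\operatorname{Spec}S/\mathrm{SL}_2],\qquad \mathcal V'=V\otimes S.$$
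The ring $S$ is regular. Let $i:\mathfrak X\to\mathfrak S$ be the inclusion. Lemma 3.1 and the Koszul complex on the three invariant equations show that $E'=\operatorname{REnd}(\mathcal V')$ is concentrated in degree zero and is a quotient of $\tilde E$.

Let $B\subset \mathrm{SL}_2$ be the upper triangular subgroup. We measure weights by $\operatorname{diag}(t^{-1},t)$. The off-diagonal entries $b_i$ and $c_i$ of $x_i$ have weights $2$ and $-2$. Write $M(j)$ for the twist of a $B$-module by the character of weight $j$. This character corresponds to $\mathcal O(j)$ on $\mathbb P^1$.

Since $\det\tilde\rho(w)=1$ in $S$, we have $A=S/(f_0,f_+,f_-)$. Here $f_0,f_+,f_-$ are the lower right, upper right and lower left entries of $f$, of weights $0,2,-2$. They generate a prime of height $3$ by (II), so their Koszul complex resolves $A$.

The upper triangular loci have coordinate rings
$$S_B=S/(c_1,c_2,c_3)=\Lambda'[b_1,b_2,b_3],\qquad A_B=\Lambda[b_1,b_2,b_3]/(f_+).$$
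Here $\Lambda'$ is the analogue of $\Lambda$ for the free group. It is regular of dimension $4$, and $\Lambda=\Lambda'/(f_0)$. In particular $f_0$ is a nonzerodivisor in $\Lambda'$.

The image of $f_+$ in $\Lambda[b]$ is a linear form. At a characteristic zero point $\delta$ of $\Lambda$, its kernel is $Z^1(\Gamma,\psi\delta^{-2})$. This has dimension $2$ unless $\psi\delta^{-2}=\varepsilon$. So $f_+$ is a nonzerodivisor in $\Lambda[b]$. We obtain $B$-equivariant exact sequences
$$0\to S_B\xrightarrow{f_0}S_B\to\Lambda[b]\to0,\qquad 0\to\Lambda[b](2)\xrightarrow{f_+}\Lambda[b]\to A_B\to0.\tag{2}$$

The element $f_-$ vanishes in $S_B$. Therefore
$$\operatorname{Tor}^S_0(A,S_B)=A_B,\qquad\operatorname{Tor}^S_1(A,S_B)=A_B(-2),\qquad \operatorname{Tor}^S_{\ge2}(A,S_B)=0.\tag{3}$$
These identifications are $B$-equivariant, because a generator of lowest weight is fixed by the unipotent radical.

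Let $\mathcal E'_j$ be the derived pushforward of $S_B(j)$ from $[\operatorname{Spec}S_B/B]$ to $\mathfrak S$. This stack is the zero locus in $\mathbb P(\mathcal V')$ of a regular section of $\mathcal O(2)^3$. This has two consequences.

First, $\mathcal E'_j$ has a filtration with graded pieces
$$R\Gamma(\mathbb P^1,\mathcal O(j-2s))^{\binom3s}\otimes S[s],\qquad 0\le s\le3.\tag{4}$$
Write $\nabla_l=\operatorname{Sym}^lV$ and $\Delta_l=\nabla_l^*$. For $j=1$ and $j=3$, (4) gives exact sequences
$$\begin{aligned}&0\to\Delta_3\otimes S\to\mathcal V'^{\,3}\to\mathcal V'\to\mathcal E'_1\to0,\\&0\to\mathcal V'\to\mathcal V'^{\,3}\to\nabla_3\otimes S\to\mathcal E'_3\to0.\end{aligned}\tag{5}$$

Second, the relative dualizing complex is $\mathcal O(4)[-2]$. Grothendieck duality gives a $\Lambda'$-linear isomorphism
$$\operatorname{RHom}(\mathcal E'_j,M)=R\Gamma\big(B,(M\otimes^L_SS_B)(4-j)\big)[-2].\tag{6}$$

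If $M$ is bounded coherent, then (6) is a perfect complex over $\Lambda'$. Indeed, $M\otimes^L_SS_B$ is bounded. Its cohomology has weights bounded below and weight spaces finite over $\Lambda'$. So only finitely many terms of the cochain complex in Lemma 3.2 contribute.

### 4.2. The window on the smooth stack

Let $\mathcal W'$ be the category of odd $M\in D^b_{\rm coh}(\mathfrak S)$ with $\operatorname{RHom}(\mathcal E'_j,M)=0$ for all $j<0$.

Call an odd bounded coherent complex $M$ *small* if the cohomology of $M\otimes^L_SS_B$ has weights at least $-3$. By (6) and Lemma 3.2, a small complex lies in $\mathcal W'$ and satisfies
$$\operatorname{Ext}^s(\mathcal E'_1,M)=H^{s-2}(M\otimes^L_SS_B)_{-3}.\tag{7}$$
Small complexes form a triangulated category. It contains $\mathcal V'$, and by (5) it contains $\mathcal E'_1$ and $\mathcal E'_3$. By (2) and (3) it also contains $i_*\mathcal E_1$ and $i_*\mathcal V$.

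Lemma 3.2, applied to $V^*\otimes S_B(j)$, gives
$$\operatorname{RHom}(\mathcal V',\mathcal E'_1)=\Lambda',\qquad\operatorname{RHom}(\mathcal V',\mathcal E'_3)=0.\tag{8}$$
From (5) and (7) we get
$$\operatorname{RHom}(\mathcal E'_1,\mathcal V')=0,\qquad\operatorname{REnd}(\mathcal E'_1)=\Lambda'.\tag{9}$$
The last isomorphism is the natural ring map, because $\operatorname{End}(\mathcal E_1')$ embeds in $\operatorname{Hom}(\mathcal V',\mathcal E_1')=\Lambda'$.

**Proposition 4.1.** The ring $E'$ has finite global dimension. The objects of $\mathcal W'$ are exactly the middle terms of triangles
$$N_1\otimes^L_{\Lambda'}\mathcal E'_1\to M\to N_0\otimes^L_{E'}\mathcal V'\tag{10}$$
with $N_1$ and $N_0$ perfect. In any such triangle, $N_1=\operatorname{RHom}(\mathcal E'_1,M)$, and there is a triangle $N_1\to\operatorname{RHom}(\mathcal V',M)\to N_0$.

*Proof.* *Global dimension.* Consider the objects that $\operatorname{RHom}(\mathcal V',-)$ takes to perfect complexes over $E'$. By (8) they include $\mathcal V'$ and $\mathcal E'_3$. By (5) they include $\nabla_3\otimes S$. The exact sequence
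$$0\to\Delta_3\to\nabla_3\to V/3V\to0$$
shows that they include $\Delta_3\otimes S$, and hence $\mathcal E'_1$.

Thus $\Lambda'$ has finite projective dimension over $E'$. Since $\Lambda'$ is regular, so do its residue fields. These are all the simple $E'$-modules. As $E'$ is finite over a complete local noetherian ring, it has finite global dimension.

*Generation.* Let $M$ be an odd quasi-coherent complex, bounded below, that is right orthogonal to $\mathcal V'$ and to all $\mathcal E'_j$ with $j\le1$. We claim that $M=0$.

For $j\le1$, the filtration (4) contains $\Delta_{4-j}\otimes S$ once. Its other pieces involve only $\Delta_l\otimes S$ with smaller odd $l$. By induction, $\operatorname{RHom}_{\mathrm{SL}_2}(\Delta_l,M)=0$ for every odd $l\geq1$. But every nonzero odd module receives a nonzero map from some Weyl module $\Delta_l$. Applying this to the lowest cohomology of $M$ proves the claim.

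*Decomposition.* Let $M\in\mathcal W'$. Put $N_1=\operatorname{RHom}(\mathcal E'_1,M)$, which is perfect. Let $M'$ be the cone of the evaluation map $N_1\otimes^L\mathcal E'_1\to M$. By (9), $M'$ is right orthogonal to $\mathcal E'_j$ for all $j\le1$.

Put $N_0=\operatorname{RHom}(\mathcal V',M')$. By finite global dimension, $N_0\otimes^L\mathcal V'$ is bounded below. The functor $\operatorname{RHom}$ out of a bounded coherent complex commutes with filtered colimits that are uniformly bounded below. So the cone of $N_0\otimes^L\mathcal V'\to M'$ satisfies the hypotheses of the claim, and vanishes.

Write $N_0$ as a filtered union of bounded complexes $N_\alpha$ of finite modules. The identity of $M'$ factors through some $N_\alpha\otimes^L\mathcal V'$. So $N_0$ is a retract of $N_\alpha$, and is perfect. The converse and the last sentence follow from (8) and (9). ∎

### 4.3. Passing to the Galois stack

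By (3) and base change for $\mathbb P(\mathcal V')\to\mathfrak S$, there are triangles
$$\mathcal E_{j-2}[1]\to Li^*\mathcal E'_j\to\mathcal E_j.\tag{11}$$

**Lemma 4.2.** An odd complex $\mathcal N\in D^b_{\rm coh}(\mathfrak X)$ lies in $\mathcal W$ if and only if $i_*\mathcal N\in\mathcal W'$. In that case $\operatorname{RHom}(\mathcal E_1,\mathcal N)=\operatorname{RHom}(\mathcal E'_1,i_*\mathcal N)$.

*Proof.* If $\mathcal N\in\mathcal W$, both assertions follow from (11). Conversely, suppose $i_*\mathcal N\in\mathcal W'$. For $j<0$ and every $r\geq0$, (11) gives
$$\operatorname{RHom}(\mathcal E_j,\mathcal N)\cong\operatorname{RHom}(\mathcal E_{j-2r},\mathcal N)[-2r].$$
All the $\mathcal E_l$ lie in degrees at most $1$. So the complexes $\operatorname{RHom}(\mathcal E_l,\mathcal N)$ are uniformly bounded below. Letting $r\to\infty$ shows that the left side vanishes. ∎

## 5. The equivalence on the Galois side

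**Proposition 5.1.** The sheaf $\mathcal T$ lies in $\mathcal W$, and $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$. Moreover,
$$\operatorname{Hom}(\mathcal V,J\mathcal V)=J,\qquad \operatorname{Hom}(J\mathcal V,\mathcal V)=J^{-1}=\{x:Jx\subset E\}.$$
The bimodule $J^{-1}/E$ is free of rank one over $\Lambda$ on each side.

*Proof.* The complexes $\mathcal E_{\pm1}$ are sheaves, because quotients of $\mathcal O(\pm1)$ on $\mathbb P(\mathcal V)$ have no higher direct image. By (11), $\mathcal E_1=i^*\mathcal E'_1$. So (5) gives a presentation
$$\mathcal V^3\to\mathcal V\to\mathcal E_1\to0.$$

Let $\mathcal K=\ker(\mathcal V\to\mathcal E_1)$. Lemma 3.2 gives $\operatorname{RHom}(\mathcal V,\mathcal E_1)=\Lambda$, and the induced map $E\to\Lambda$ is the quotient map. Hence $\operatorname{RHom}(\mathcal V,\mathcal K)=J$. Since $\mathcal K$ is a quotient of $\mathcal V^3$, we have $\mathcal K=J\mathcal V$.

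Let $\mathcal N$ be $\mathcal V$ or $\mathcal K$. Then $i_*\mathcal N$ is small, so $\mathcal N\in\mathcal W$. It is also a quotient of $\mathcal V'^{\,3}$, so $\mathcal N\otimes_SS_B$ has weights at least $-1$. By Lemma 4.2 and (7),
$$\operatorname{Ext}^s(\mathcal E_1,\mathcal N)=0\quad\text{for }s\ge2.$$
We know that $\operatorname{Ext}^{>0}(\mathcal V,\mathcal N)=0$. It follows that $\operatorname{Ext}^{>0}(\mathcal K,\mathcal N)=0$.

The sheaves $\mathcal K\subset\mathcal V$ are torsion free over $R$ and agree over $K$. So $\operatorname{Hom}(\mathcal K,\mathcal V)=J^{-1}$. By (3) and (7), as right $E$-modules,
$$J^{-1}/E=\operatorname{Ext}^1(\mathcal E_1,\mathcal V)=(V\otimes A_B(-2))_{-3}\cong\Lambda.$$

The left action of $E$ commutes with the right action, so it factors through the commutative ring $\operatorname{End}_\Lambda(\Lambda)$. Thus $JJ^{-1}\subset E$.

The anti-involution $\iota(g)=\psi(g)g^{-1}$ of $E$ preserves $J$. We have just shown that $J^{-1}\subset\{x:Jx\subset E\}=\iota(J^{-1})$. Applying $\iota$ gives equality. It also shows that $J^{-1}/E$ is free of rank one on the left. ∎

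It follows that
$$\operatorname{End}(\mathcal T)=\begin{pmatrix}E&J^{-1}\\J&E''\end{pmatrix},\qquad E''=\{y\in E\otimes_RK:yJ\subset J\}.\tag{12}$$
This is a finite $R$-algebra. We show in §6 that $E''=E$.

**Proposition 5.2.** The functor $\Phi=\operatorname{RHom}(\mathcal T,-)$ is an equivalence from $\mathcal W$ to the bounded derived category of finite right $\operatorname{End}(\mathcal T)$-modules.

*Proof.* By the *degrees* of a complex we mean those in which it has nonzero cohomology. Let $\mathcal N\in\mathcal W$ and take the triangle (10) for $i_*\mathcal N$. We have triangles
$$N_1\to\operatorname{RHom}(\mathcal V,\mathcal N)\to N_0,\qquad N_1\to\operatorname{RHom}(\mathcal V,\mathcal N)\to\operatorname{RHom}(J\mathcal V,\mathcal N).$$
So $\Phi(\mathcal N)$ is bounded with finite cohomology modules. Every degree of $\Phi(\mathcal N)$ is within distance $1$ of a degree of $N_0\oplus N_1$, and conversely.

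Since $E'$ and $\Lambda'$ have finite global dimension, (10) gives a constant $C$, independent of $\mathcal N$, with the following property.

(∗) Every degree of $\mathcal N$ is within distance $C$ of a degree of $\Phi(\mathcal N)$.

*Full faithfulness.* For a perfect complex $P$ we have $\Phi(P\otimes\mathcal T)=P$, by Proposition 5.1. Choose a perfect $P\to\Phi(\mathcal N)$ whose cone lies in degrees at most $-s$. By (∗), the cone of $P\otimes\mathcal T\to\mathcal N$ lies in degrees at most $C-s$. For a given $\mathcal N'\in\mathcal W$ and $s$ large, we get
$$\operatorname{Hom}(\mathcal N,\mathcal N')=\operatorname{Hom}(P\otimes\mathcal T,\mathcal N')=\operatorname{Hom}(P,\Phi\mathcal N')=\operatorname{Hom}(\Phi\mathcal N,\Phi\mathcal N').$$

*Essential surjectivity.* It suffices to reach each finite module $X$. Let $P$ be the part in degrees $[-2s,0]$ of a resolution of $X$ by finite projectives. Put $\mathcal N=P\otimes\mathcal T$.

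The complex $P=\Phi(\mathcal N)$ has cohomology only in degrees $0$ and $-2s$. For $s$ large, no term of (10) has cohomology near degree $-s$. Applying $\tau^{\ge-s}$ or $\tau^{<-s}$ to (10) therefore gives a triangle of the same form, with $N_0$ and $N_1$ replaced by their truncations.

So $\tau^{\ge-s}\mathcal N$ and $\tau^{<-s}\mathcal N$ lie in $\mathcal W$. Their images under $\Phi$ have degrees within distance $2$ of $0$ and of $-2s$ respectively. Hence $\Phi(\tau^{\ge-s}\mathcal N)=\tau^{\ge-s}P=X$. ∎

## 6. Comparison with GL₂(ℚ_p)

Let $\mathfrak C$ be the category Pontryagin dual to $\mathfrak B$. Call an object *finite* if its cosocle has finite length. Let $P_0$ be the sum of the projective envelopes of the $\pi^\vee$, where $\pi$ runs over the infinite-dimensional irreducibles in $\mathfrak B$.

We use the following results of [PT]. By Theorem A, the torsion-free quotient of $E$ that appears there is $E$ itself.

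- **(P1)** Colmez's functor $\check{\mathbf V}$ is an exact functor from $\mathfrak C$ to compact left $E$-modules. The ring $R$ acts centrally on $\mathfrak C$, compatibly with $\check{\mathbf V}$. Homomorphisms between finite objects form finite $R$-modules. (Theorems 1.2–1.4.)
- **(P2)** $\check{\mathbf V}$ is fully faithful on finite projectives, and $\check{\mathbf V}(P_0)\cong E$. (Propositions 4.15, 4.17 and 4.18, the proof of Corollary 4.16, and Theorem 6.13.)
- **(P3)** For every finite projective $P$ there is a map $P_0^r\to P$ whose cokernel is a finite $\mathcal O$-module. (Lemma 4.5 and Corollary 4.13.)

Let $\mathsf U$ be the upper unipotent subgroup of $\mathrm{GL}_2(\mathbb Q_p)$. We also use these properties of the functor of ordinary parts ([Em], [EP], [PT, Lemma 4.4]).

- **(O1)** $\operatorname{Ord}$ commutes with filtered unions. Up to a twist, $R^1\operatorname{Ord}\pi$ is the space of coinvariants $\pi_{\mathsf U}$. The higher derived functors vanish.
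- **(O2)** For irreducible $\pi\in\mathfrak B$, $\operatorname{Ord}\pi$ is zero if $\pi$ is a character, and one-dimensional otherwise. Applied to the injective envelope of $\pi$, $\operatorname{Ord}$ gives the injective envelope of a character of the torus, with central character $\zeta$.

The next lemma generalizes resolutions found in [Pa1].

**Lemma 6.1.** There is a finite projective $P_1$ such that $P_0\oplus P_1$ generates $\mathfrak C$, together with an exact sequence of left $E$-modules
$$0\to E\to\check{\mathbf V}(P_1)\to\Lambda\to0.$$

*Proof.* Let $P$ be a finite projective generator. Put $\Omega(N)=\operatorname{Ord}(N^\vee)^\vee$. This functor is right exact, so on finite objects
$$\Omega(N)=\operatorname{Hom}(P,N)\otimes_{\operatorname{End}P}\Omega(P).$$
By (O1), (O2) and Nakayama's lemma, the compact module $\Omega(P)$ is finitely generated of projective dimension at most one. Its minimal resolution is obtained by applying $\operatorname{Hom}(-,P)$ to a map $u:P'_0\to P_1$ of finite projectives. For finite $N$ we get a functorial exact sequence
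$$0\to((N^\vee)_{\mathsf U})^\vee\to\operatorname{Hom}(P_1,N)\to\operatorname{Hom}(P'_0,N)\to\Omega(N)\to0.\tag{13}$$

By minimality, the middle map vanishes when $N$ is simple. So $P'_0\cong P_0$ by (O2). Characters have nonzero $\mathsf U$-coinvariants, so their duals are quotients of $P_1$. Hence $P_0\oplus P_1$ is a generator.

*The cokernel.* Let the torus act on $\Lambda^\vee$ through $\delta\otimes\zeta\delta^{-1}$, and let $\mathcal M$ be the dual of the parabolic induction of $\Lambda^\vee$. The irreducible subquotients of $(N^\vee)_{\mathsf U}$ are among the characters $\chi_i\otimes\zeta\chi_i^{-1}$. So it is a discrete $\Lambda$-module, and Frobenius reciprocity gives
$$\operatorname{Hom}(\mathcal M,N)=((N^\vee)_{\mathsf U})^\vee.$$
Thus $\mathcal M$ is finite. By (13) and Yoneda's lemma, $\operatorname{coker}u\cong\mathcal M$.

Parabolic induction and $\check{\mathbf V}$ are exact, and $\check{\mathbf V}$ sends the dual of a mod $p$ principal series to a line. So $\check{\mathbf V}(\mathcal M)$ is free of rank one over $\Lambda$. By Colmez's computation for principal series [Co], $\Gamma$ acts on each characteristic zero specialization through $\delta$. Since $\Lambda$ is reduced and flat, $\check{\mathbf V}(\mathcal M)\cong\Lambda$ as an $E$-module.

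*Injectivity.* By (O2), $\Omega(P_0)$ is a finite direct sum of rank one free modules over three-dimensional deformation rings of characters. The ring $R$ acts through finite homomorphisms to these rings. Since $R$ is a domain of dimension $4$, some nonzero $z\in R$ kills $\Omega(P_0)$.

By (13), multiplication by $z$ on $P_0$ factors through $u$. Since $E$ is torsion free, $\check{\mathbf V}(u)$ is injective. ∎

**Proposition 6.2.** We have $\check{\mathbf V}(P_1)\cong J^{-1}$ and $E''=E$.

*Proof.* Put $Q=\check{\mathbf V}(P_1)$. Call a prime $\mathfrak p\subset R$ *large* if $\dim R/\mathfrak p\ge2$. For such a prime, the cokernel in (P3) is killed by some $z\notin\mathfrak p$. So multiplication by $z$ on $P_1$ factors through $P_0^r$. Hence $Q_{\mathfrak p}$ is projective over $E_{\mathfrak p}$.

By Proposition 5.1,
$$\operatorname{Ext}^1_E(\Lambda,E)=\operatorname{Hom}_E(J,E)/E=J^{-1}/E.$$
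Explicitly, choose $v\in Q$ lifting $1\in\Lambda$. There is $x\in J^{-1}$ with $av=ax$ for all $a\in J$, and the class of $Q$ is the image $\bar x$ of $x$. Sending $v$ to $x$ gives a map $Q\to J^{-1}$ that is the identity on $E$. It is an isomorphism if $\bar x$ generates $J^{-1}/E$ as a left module.

Since $J^{-1}/E$ is free of rank one over the commutative ring $\Lambda$ on both sides, its left and right submodules coincide. At a large prime, projectivity of $Q_{\mathfrak p}$ shows that $\bar x$ generates $\operatorname{Ext}^1_E(\Lambda,E)_{\mathfrak p}$ as a right module. So $(J^{-1}/E)/\Lambda\bar x$ has dimension at most $1$.

This quotient has the form $\Lambda/\lambda\Lambda$. By the principal ideal theorem it is either zero or of dimension at least $2$. So it is zero, and $Q\cong J^{-1}$.

At a large prime, $J^{-1}_{\mathfrak p}$ is now projective. Also $\operatorname{Hom}_E(J^{-1},E)$ is the right annihilator of $J^{-1}/E$, which is $J$. The dual basis lemma gives $1\in(JJ^{-1})_{\mathfrak p}$. So every $y\in E''$ satisfies
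$$y\in(yJJ^{-1})_{\mathfrak p}\subset(JJ^{-1})_{\mathfrak p}\subset E_{\mathfrak p}.$$
Thus the submodule $E''/E$ of $J^{-1}/E\cong\Lambda$ vanishes at all large primes. All associated primes of the $R$-module $\Lambda$ are large, so $E''=E$. ∎

**Proof of Theorem B.** By (12), $\mathbb E=\operatorname{End}(\mathcal T)$ is a finite $R$-algebra. By (P2),
$$\operatorname{End}(P_0\oplus P_1)=\operatorname{End}_E(E\oplus J^{-1}).$$
Maps between these summands are right multiplications by elements of $E\otimes_R K$. We have seen that $\operatorname{Hom}_E(J^{-1},E)=J$.

If $J^{-1}y\subset J^{-1}$, then $J^{-1}yJ\subset E$. Hence $yJ\subset J$, so $y\in E''=E$. Therefore
$$\operatorname{End}(P_0\oplus P_1)=\mathbb E^{\rm op}.$$
By Gabriel's theorem, as recalled in [PT, §4.1], the functor $\pi\mapsto\operatorname{Hom}(P_0\oplus P_1,\pi^\vee)^\vee$ is an equivalence from $\mathfrak B$ to discrete right $\mathbb E$-modules.

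The centre of $\mathfrak B$ is the centre of $\mathbb E$, which is the centre of $E$. The representation over $\operatorname{Frac}A$ is absolutely irreducible, since $\Lambda\otimes_RK=0$. So a central element of $E=M_2(A)^G$ is a scalar matrix. It lies in $A^G=R$ by Theorem A. By (P1), this identification is the Paškūnas–Tung map. ∎

**Proof of Theorem C.** The first assertion follows from Propositions 5.1, 5.2 and 6.2.

By the Artin–Rees lemma, the bounded derived category of finite length $\mathbb E$-modules is the full subcategory of $D^b(\text{finite }\mathbb E\text{-modules})$ with $\mathfrak m_R$-power torsion cohomology. Define $\mathfrak A$ as the equivalence of Theorem B followed by $\Phi^{-1}$.

On either side, a bounded complex has $\mathfrak m_R$-power torsion cohomology exactly when a power of $\mathfrak m_R$ kills its identity. Since $\Phi$ is $R$-linear, the essential image is as stated.

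Finally, the exact functors $\operatorname{Hom}(P_0,-)$ and $\check{\mathbf V}$ agree on finite projectives by (P2), and hence on all finite objects. Therefore
$$\operatorname{RHom}(\mathcal V,\mathfrak A(\pi))=\operatorname{Hom}(P_0,\pi^\vee)^\vee=\check{\mathbf V}(\pi^\vee)^\vee.\qquad∎$$
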